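# A Constant-Factor Approximation for Machine Minimization, with an Application to Strip Packing with Windows

Claude

*Autonomous unpublished manuscript*

**Abstract.** In *strip packing with windows*, rectangles must be packed without overlap or rotation into a strip of minimum height, and each rectangle must stay within its own horizontal interval. When all heights are equal, this is *machine minimization*: run $n$ jobs with release times and deadlines, without preemption, on as few machines as possible.

Already in this case, no ratio below 2 is possible even in pseudo-polynomial time, unless P = NP. The best known ratio is $O(\sqrt{\log n/\log\log n})$, due to Chuzhoy, Guha, Khanna and Naor [FOCS04]. Whether a constant ratio is achievable has been open since then.

We give a deterministic polynomial-time $O(1)$-approximation for machine minimization. Its main step is a repacking argument, in which a job that loses its place to another job is moved next to the window of that job. For rectangles of arbitrary heights we obtain the ratio $O(\log\log n)$, improving on the $O(\log n/\log\log n)$ given by randomized rounding.

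## 1 Introduction

Strip packing asks for an axis-parallel, non-overlapping placement of rectangles in a vertical strip of given width, using as little height as possible. In many applications the horizontal axis is time, and a task cannot be moved arbitrarily along it. We consider the version that includes this restriction.

Formally, the strip has width $T\in\mathbb N$ and there are $n$ rectangles. Rectangle $j$ has a width $p_j$, a height $h_j$ and a *window* $W_j=[r_j,d_j)\subseteq[0,T)$ of length at least $p_j$. All numbers are integers encoded in binary. A packing is feasible if the rectangles have disjoint interiors and the horizontal projection of each lies in its window. The goal is a feasible packing of minimum height.

If every window is $[0,T)$, this is ordinary strip packing. If every window has length $p_j$, it is dynamic storage allocation. If all heights are equal, the rows of the packing are machines and we obtain *machine minimization*, which is bin packing with release times and deadlines. Windows also arise in peak demand reduction in smart grids [23].

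Without windows, a $(5/3+\varepsilon)$-approximation is known in polynomial time [12]. In pseudo-polynomial time, Nadiradze and Wiese [20] obtained $7/5+\varepsilon$. Gálvez, Grandoni, Ingala and Khan [9], and independently Jansen and Rau [15], improved this to $4/3+\varepsilon$. The threshold was later shown to be $5/4$ [13, 16].

With windows, not even the order of magnitude of the best ratio was known. Deciding whether one machine suffices is strongly NP-complete [10], which excludes ratios below 2. Randomized rounding [22] gives $O(\log n/\log\log n)$, and this matches the integrality gap of the natural linear program [4]. Chuzhoy, Guha, Khanna and Naor [4] strengthened that program and found schedules on $O(k^2)$ machines, where $k$ is the optimum. This yields the ratio $O(\sqrt{\log n/\log\log n})$, which to our knowledge has not been improved. A constant ratio was announced in [3], but the claim was withdrawn in an erratum.

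### 1.1 Our contribution and techniques

We show that a schedule on $O(k)$ machines can be computed in deterministic polynomial time, with no resource augmentation (Theorem 14). The constant is large and we do not optimize it. For arbitrary heights we derive an $O(\log\log n)$-approximation, and a constant ratio when all heights are within a constant factor of each other (Theorem 15).

We start from the recursive linear program of [4]. It sorts the jobs into $O(k)$ *levels*, according to how many machines are needed inside their windows. Each level can be scheduled on $O(k)$ machines. However, all levels may want the same part of the strip, and this causes the quadratic bound.

We first make every level *thin*: in any interval, the jobs of one level with windows inside that interval have total width at most a constant times its length. Then we assign the jobs to *containers*, so that each point lies in $O(k)$ containers and no single level overfills a container.

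Our repacking lemma resolves the competition between levels. In each container, the jobs of the lowest levels stay. Every other job is matched to a job of lower level in the same container, and is moved next to that job's window. By thinness, this needs only $O(1)$ extra machines per level. The shifting resembles linear grouping [8], and the plan of repacking displaced rectangles within a container packing follows [9].

This argument does not apply to jobs that fit into a container only at the very end of their windows. We reduce those jobs to instances with a tree structure and $O(\log^{2/5}n)$ jobs per node, which we solve by dynamic programming.

### 1.2 Related work

Constant ratios for machine minimization were known in special cases, such as equal release times or equal processing times [6, 24]. Other results use faster machines. Bansal et al. [1] allow a constant speed-up, and Im, Li, Moseley and Torng [14] give a quasi-polynomial-time 2-approximation with speed $1+\varepsilon$. If each job has an arbitrary list of allowed intervals instead of a window, the problem is $\Omega(\log\log n)$-hard to approximate under a standard complexity assumption [5].

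Dynamic storage allocation admits a $(2+\varepsilon)$-approximation [2]. Demand strip packing, where only the total height above each point matters, admits a $(3/2+\varepsilon)$-approximation in the absence of windows [7]. Versions with many bins are studied in [17, 18].

### 1.3 Organization of the paper

Section 2 contains the rounding tools and classifies the jobs. Section 3 proves the repacking lemma. Section 4 uses it to reduce the problem to tree-structured instances, and Section 5 solves these. Section 6 treats arbitrary heights, and Section 7 lists open questions.

## 2 Preliminaries and notations

Until Section 6 all heights are equal, and we call the rectangles *jobs*. We assume $n\ge4$, and logarithms have base 2. Intervals are half-open unless stated otherwise. An interval $[u,v)$ *touches* a point $z$ if $u\le z\le v$. We write $q_j$ for the power of two with $p_j\le q_j<2p_j$.

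The *overlap* of a family of intervals, counted with repetitions, is the largest number of members containing one point. The *load* of a weighted family is the largest total weight of the members containing one point.

A *placement* of $j$ is an interval $I\subseteq W_j$ of length $p_j$. A *schedule* picks one placement per job, and its load is the number of machines it needs. Rounding all left endpoints down to integers does not increase the load. We write $k$ for the optimal load.

A *fractional schedule* gives each job finitely many placements with weights summing to one. The *volume* of a weighted placement is its weight times its length. Placements of load $L$ inside an interval $A$ have total volume at most $L|A|$. If some jobs each have weight at least $1/2$ on placements of a certain kind, we may *restrict* to that kind by deleting the other placements and rescaling. This at most doubles loads and volumes.

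A set of jobs is *easy* if we can schedule it in polynomial time with load $O(k)$. All hidden constants are absolute. We will partition the input into a constant number of easy sets.

### 2.1 Rounding fractional schedules

**Lemma 1.** *Let $c\ge1$ be an integer, and consider a fractional schedule of load $L$. Suppose each job $j$ has weight at least $1/c$ on placements whose left endpoints lie in one closed interval of length $cp_j$. Then we can compute a schedule of load at most $4c^2L$.*

*Proof.* Some closed subinterval of length $p_j/2$ contains left endpoints of total weight at least $1/(2c^2)$. Start $j$ at their weighted median. Among these placements, those starting no later than the median contain the left half of the chosen placement. Those starting no earlier contain its right half. So $j$ had weight at least $1/(4c^2)$ at every point it now occupies. ∎

A job $j$ *fits* an interval $S$ if either

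- $S\subseteq W_j$ and $p_j\le |S|$, or
- $j$ has a placement inside $S$ and $p_j\ge |S|/12$.

In both cases $S$ meets $W_j$ and $p_j\le|S|\le12|W_j|$.

**Lemma 2.** *Consider a family of intervals, called containers, of overlap $M$. Suppose the jobs are fractionally assigned to containers that they fit, and each container $S$ receives volume $O(|S|)$. Then we can compute a schedule of load $O(M)$.*

*Proof.* The rounding theorem of Lenstra, Shmoys and Tardos [19] gives, in polynomial time, an integral assignment within the support of the fractional one. The volume of each container grows by at most the largest width fractionally assigned to it. So $S$ still receives volume $O(|S|)$.

Only $O(1)$ jobs in $S$ have width at least $|S|/12$, and each gets its own row in $S$. The windows of the other jobs contain $S$, and Next-Fit packs them into $O(1)$ rows of length $|S|$. ∎

**Lemma 3.** *Consider weighted intervals with positive integer ranks. Suppose that for every integer $\rho\ge1$, those of rank at most $\rho$ have load at most $c\rho$. Split the weight of each interval of rank $\rho$ equally among the integers in $(\rho/2,\rho]$. Then each integer receives load at most $4c$.*

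*Proof.* The integer $i$ receives weight only from ranks in $[i,2i)$. These have load at most $2ci$, and its share of each is at most $2/i$. ∎

The *pieces* of an interval $[u,v)$ are the intervals $[u+2^s,u+2^{s+1})$ and $[v-2^{s+1},v-2^s)$, for integers $s\ge0$ with $2^{s+1}\le v-u$. We call them *left* and *right* pieces, respectively. Their overlap is at most 2.

A *zone* is an interval together with a point, its *anchor*. The next lemma is in the spirit of the rounding in [4]. We need its bound to be additive in $L$ and $M$.

**Lemma 4.** *Consider a fractional schedule of load $L$ and a family of zones of overlap $M$. Suppose each placement is assigned to a zone that contains it and whose anchor is touched by the window of its job. Then we can compute a schedule of load $O(L+M)$.*

*Proof.* Call a placement of $j$ *marginal* if it is within distance $8p_j$ of an end of $W_j$. Jobs with weight at least $1/2$ on marginal placements are scheduled by Lemma 1 with $c=8$. Restrict the other jobs to their non-marginal placements.

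Fix a zone with anchor $z$, and let $f(t)$ be the total weight of its placements that contain $t$. For $i\ge1$, an *$i$-layer* is a maximal interval on which $f>i-1$. A point $t$ lies in $\lceil f(t)\rceil$ layers. Hence the layers of all zones have overlap at most $2L+M$.

Give a placement $I$ the rank $\lceil\min_I f\rceil$. It lies in an $i$-layer for every $i$ up to its rank. A placement of rank at most $\rho$ containing $t$ meets the nearest step of $f$ of value at most $\rho$ on the left or on the right of $t$. So these placements have load at most $2\rho$. By Lemma 3, we can distribute the placements among layers containing them, with load at most 8 per layer.

Fix a layer $B$, and let $z_B$ be the point of its closure nearest to $z$. The windows of its jobs touch $z_B$, and $z_B$ splits $B$ into two sides. For a placement $I$ of $j$ in $B$, let $e$ be the larger distance from $z_B$ to an end of $I$.

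- If $e\ge2q_j$, choose $s$ with $2^{s+1}\le e<2^{s+2}$. On the side where $e$ is attained, use the piece between distances $2^s$ and $2^{s+1}$ from $z_B$.
- If $e<2q_j$ and some side has length at least $2q_j$, use its piece between distances $q_j$ and $2q_j$ from $z_B$. This piece lies in $W_j$ because $I$ is not marginal.
- Otherwise $|B|<4q_j<8p_j$, and we use $B$ itself.

In each case $j$ fits the chosen container. The layer receives volume at most $8|B|$. A piece $S$ receives only placements lying within distance $4|S|$ of $z_B$, hence volume at most $64|S|$. The containers have overlap $O(L+M)$, so Lemma 2 applies. ∎

### 2.2 Two linear programs

Let $E$ consist of $0$, $T$ and all points $r_j$, $r_j+1$, $d_j$. These points cut $[0,T)$ into *segments*. Each job $j$ gets polynomially many *candidate* placements:

- one integral placement for each nonempty set that occurs as the set of points of $E$ touched by an integral placement of $j$;
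- $\min\{n,\lfloor |S|/p_j\rfloor\}$ disjoint placements in each segment $S\subseteq W_j$ with $|S|>p_j$.

**Lemma 5.** *A schedule of a subset of the jobs, with integral endpoints and load $L\ge1$, can be turned into a fractional schedule on candidates with load at most $7L$. For no interval with endpoints in $E$ does the weight of the placements containing it increase.*

*Proof.* Replace each placement that touches $E$ by the candidate touching the same points of $E$. If that candidate meets a segment, the original touches an end of the segment. Each point is touched by at most $2L$ originals, so these candidates have load at most $4L$.

Every other placement lies strictly inside a segment $S$. Spread it equally over the job's disjoint candidates in $S$, which adds at most $1/n+2p_j/|S|$ at any point. These placements contribute at most $1+2L$ in total, and they contain no interval with endpoints in $E$. ∎

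By linear programming we compute a fractional schedule $x$ of load at most $7k$. By Lemma 1, the jobs with $|W_j|<400p_j$ are easy. We remove them and assume that some jobs remain. Now no placement equals its window, and no window lies inside a segment.

For an interval $K$ with endpoints in $E$, let $J(K)$ be the set of jobs with windows inside $K$. Following [4], we define a lower bound $m(K)$ recursively. If $J(K)$ is empty, then $m(K)=0$. Otherwise $m(K)$ is the least integer $\mu\ge1$ for which $J(K)$ has a fractional schedule $y^K$ on candidates such that:

1. its load is at most $7\mu$;
2. for every $U\subsetneq K$ with endpoints in $E$ and $J(U)\ne\emptyset$, the placements containing $U$ have total weight at most $\mu-m(U)$.

**Lemma 6.** *The function $m$ is monotone under inclusion, and $m(K)$ is at most the optimal load of $J(K)$. All values $m(K)$ and schedules $y^K$ can be computed in polynomial time.*

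*Proof.* Monotonicity follows from condition 2. Take an optimal schedule of $J(K)$, of load $\mu$. By induction, some point of $U$ lies in at least $m(U)$ placements of jobs in $J(U)$. A placement containing $U$ belongs to a job outside $J(U)$. So at most $\mu-m(U)$ placements contain $U$, and Lemma 5 gives both conditions.

There are $O(n^2)$ intervals $K$. Each requires at most $n$ linear programs of polynomial size. ∎

### 2.3 Classification of jobs

Let $\lambda(K)$ be the load of $x$ restricted to $J(K)$, rounded up. Define
$$\varphi(K)=m(K)+\lambda(K),\qquad D=\varphi([0,T)).$$
Then $2\le D\le8k$.

We build partitions $P_0,\dots,P_D$ of $[0,T)$ into *cells*. To obtain $P_a$, start from $P_{a-1}$, or from the segments if $a=0$. Then merge adjacent cells as long as some two have a union with $\varphi\le a$. Thus the partitions are nested, every cell of $P_a$ has $\varphi\le a$, and every union of two adjacent cells of $P_a$ has $\varphi\ge a+1$. The partition $P_D$ has one cell. These objects stay fixed when we remove further jobs.

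The *level* $\ell_j\ge1$ of job $j$ is the least $a$ such that $W_j$ lies in a cell of $P_a$. We call that cell $K_j$. A placement is *$a$-short* if it meets at most three cells of $P_a$, and *$a$-long* otherwise. A *request* is a triple $(j,I,a)$, where $0\le a<\ell_j$ and $I$ is an $a$-short placement of $j$. We call $a$ its *index*.

**Lemma 7.**

*(a) For each $\ell$, the $(\ell-1)$-long placements of jobs of level $\ell$ have load at most 4 in $x$.*

*(b) We can compute weighted requests, of total weight one per job, such that the requests of any fixed level and index have load at most 28.*

*Proof.* Fix a cell $K$ of $P_\ell$, and consider the jobs of level $\ell$ inside it. An $a$-long placement that meets the $i$-th cell of $P_a$ contains two adjacent cells among those numbered $i-2,\dots,i+2$. So each $a$-long placement through a given point contains one of at most four unions $U\subseteq K$ of two adjacent cells.

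Each such union has $\varphi(K)-\varphi(U)\le\ell-a-1$. Since $m$ and $\lambda$ are both monotone,
$$m(K)-m(U)\le\ell-a-1\quad\text{and}\quad\lambda(K)-\lambda(U)\le\ell-a-1.$$

For (a), take $a=\ell-1$, so that $\lambda(K)=\lambda(U)$. The jobs of $J(U)$ have load greater than $\lambda(K)-1$ at some point of $U$. The placements containing $U$ belong to other jobs, so their weight is less than 1.

For (b), use $y^K$. By condition 2, its $a$-long placements have load at most $4(\ell-a-1)$. In particular, all its placements are $(\ell-1)$-short. Let the rank of a placement be the number of indices $a\in\{0,\dots,\ell-1\}$ for which it is $a$-short. By nestedness, these are the largest indices.

For $\rho<\ell$, placements of rank at most $\rho$ are $(\ell-\rho-1)$-long, so their load is at most $4\rho$. For $\rho\ge\ell$, their load is at most $7m(K)\le7\rho$. Apply Lemma 3, and give the share of the integer $i$ to the index $\ell-i$. ∎

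Consider the jobs with $x$-weight at least $1/2$ on $(\ell_j-1)$-short placements. For each $a<D$ and each endpoint $z$ of a cell of $P_a$, form a zone with anchor $z$ from the at most three nearest cells on each side of $z$. These zones have overlap at most $6D$.

If an $(\ell_j-1)$-short placement of $j$ meets a cell of $P_{\ell_j-1}$, then $W_j$ touches an end of that cell, and the zone of that end contains the placement. So these jobs are easy by Lemma 4, and we remove them.

Restrict the remaining jobs to their $(\ell_j-1)$-long placements. By Lemma 7(a), this gives a fractional schedule $x'$ in which each level has load at most 8. Hence every level $\ell$ is now *thin*:
$$\sum_{j:\ \ell_j=\ell,\ W_j\subseteq A}p_j\le8|A|\qquad\text{for every interval }A.\tag{1}$$

Next we use the Whitney decomposition. A *dyadic* interval has the form $[i2^s,(i+1)2^s)$ with $i,s\in\mathbb Z$. The *Whitney intervals* of $A$ are the maximal dyadic intervals $H\subseteq A$ at distance at least $48|H|$ from both ends of $A$. They partition the interior of $A$. By maximality, every point in the closure of $H$ has distance between $48|H|$ and $98|H|$ from the nearer end of $A$. So adjacent Whitney intervals differ in length by a factor of at most 2.

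**Lemma 8.** *For each level, fix a family of disjoint intervals. Consider any set of remaining jobs in which each window $W_j$ lies in an interval $A_j$ of the family of its level. Those jobs whose window is not inside a Whitney interval of $A_j$ are easy.*

*Proof.* Let $H$ be the Whitney interval containing the midpoint of $W_j$. Then $|H|\ge|W_j|/196$.

If $W_j$ contains $H$ or one of its two neighbors, assign $j$ to such an interval $S$. Then $|S|\ge|W_j|/400\ge p_j$. The windows assigned to $S$ lie in an interval of length $800|S|$, so $S$ receives volume $O(|S|)$ by (1). These containers have overlap at most $D$, and Lemma 2 applies.

Otherwise $W_j$ lies in the union of two adjacent Whitney intervals and touches their common endpoint. These unions form zones of overlap at most $2D$, and Lemma 4 applies with $x$. ∎

Apply Lemma 8 with $A_j=K_j$ and remove the easy jobs. Each remaining window $W_j$ lies in a Whitney interval $H_j$ of $K_j$, the *home* of $j$.

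A point in the interior of a home $H$ is *critical* for $H$ if it is an endpoint of a cell of length at least $|H|/D$ in one of $P_0,\dots,P_{D-1}$. In each partition at most $D+2$ such cells meet $H$. So $H$ has at most $4D^2$ critical points. A job is *exceptional* if the interior of its window contains a critical point of its home, and *regular* otherwise.

## 3 A repacking lemma

Lemma 2 needs a bound on the total volume in each container. For the remaining jobs, a bound for each level separately is enough.

**Lemma 9 (Repacking Lemma).** *Suppose some of the remaining jobs are fractionally assigned to containers that they fit, and the containers have overlap $O(k)$. Suppose also that, for an absolute constant $c$, each level puts volume at most $c|S|$ into each container $S$. Then these jobs are easy.*

*Proof.* For each level and each home $H=[u,v)$ of that level, add two containers
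$$H^-=[u-24|H|,\ u-12|H|),\qquad H^+=[v+12|H|,\ v+24|H|).$$
They lie in the cell of which $H$ is a Whitney interval. Their points have distance between $24|H|$ and $122|H|$ from the nearer end of that cell. For a given point and level, this leaves three possible values of $|H|$, with at most 24 homes for each value. So the new containers have overlap at most $72D$.

Fix an original container $S$. Lay out its volume along an interval $[0,V)$, in order of nondecreasing level. The volume in $[0,c|S|)$ stays in $S$. The volume at a position $t\ge c|S|$ is *matched* to the volume at position $t-c|S|$. Each level occupies an interval of length at most $c|S|$. So if volume of $j$ is matched to volume of $j'$, then $\ell_{j'}<\ell_j$.

Let $H=H_{j'}$. Since $j'$ fits $S$, the container $S$ meets $H$ and has length at most $12|H|$. Since $j$ fits $S$, we have $p_j\le12|H|$, and $W_j$ contains a point within distance $12|H|$ of $H$.

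On the other hand, $W_j$ is not inside $K_{j'}$, because $\ell_j>\ell_{j'}$. Both ends of $K_{j'}$ are at distance at least $48|H|$ from $H$. Hence $W_j$ contains $H^-$ or $H^+$, and $j$ fits that container. We move the matched volume of $j$ there.

Over all original containers, the volume matched to a job $j'$ is at most $p_{j'}$. By (1), the containers $H^-$ and $H^+$ therefore receive volume at most $8|H|$. Each original container $S$ keeps volume at most $c|S|$. Lemma 2 completes the proof. ∎

## 4 A structural lemma

A set of jobs is an *$N$-separated instance* if it is distributed over the nodes of a rooted forest with the following properties.

- Every root-to-leaf path has at most $D$ nodes.
- Each node $v$ has an interval $H_v$ and at most $N$ jobs, whose windows lie in $H_v$.
- The intervals of the roots are disjoint. The intervals of the children of $v$ are disjoint subintervals of $H_v$.
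- If $j$ is a job of $v$, $u$ is a child of $v$, and $W_j$ meets $H_u$, then $p_j>|H_u|$.

This section proves the following reduction.

**Lemma 10.** *In polynomial time, the jobs can be partitioned into $O(1)$ easy sets and $O(1)$ instances that are $N$-separated, where $N=O(\log^{2/5}n)$.*

### 4.1 Regular jobs

**Lemma 11.** *The regular jobs are easy.*

*Proof.* We sort their requests from Lemma 7(b) into five cases. In the first four, we assign the request to a container that its job fits. The containers are all pieces of cells and all unions of at most three consecutive cells, in each of $P_0,\dots,P_{D-1}$. Containers from different partitions are regarded as distinct. Their overlap is at most $8D$. In each case we bound the volume that one level sends to a container.

Consider a request $(j,I,a)$, and write $q=q_j$. Call a cell of $P_a$ *wide* if its length is at least $2q$.

**Case 1: $I$ meets no wide cell.** Use the union $S$ of the cells met by $I$. Then $|S|<6q<12p_j$, so $j$ fits $S$. One level sends volume at most $28|S|$.

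Otherwise fix a wide cell $G=[u,v)$ met by $I$. Since $a<\ell_j$, we have $r_j<u$ or $d_j>v$. We describe the requests with $r_j<u$. The others are treated symmetrically, which at most doubles the bounds.

**Case 2: $d_j\ge u+2q$.** Let $u+e$ be the right end of $I\cap G$, and choose $s$ with $2^{s+1}\le\max\{e,2q\}<2^{s+2}$. Use the left piece $S$ of $G$ of length $2^s$. It lies in $W_j$, and $|S|\ge q$. Moreover, $I\subseteq[u-|S|,u+5|S|)$. So one level sends volume at most $168|S|$.

In all remaining cases,
$$r_j<u<d_j<u+2q\le v\qquad\text{and}\qquad I\subseteq[u-q,\ u+2q).\tag{2}$$
Hence such requests with a given level, index, cell $G$ and value $q$ have volume at most $84q$.

**Case 3: $W_j$ contains a wide cell.** By (2), that cell lies to the left of $G$. So $W_j$ contains the last wide cell before $G$. Use the left piece $S$ of length $q$ of this last wide cell. The container $S$ determines $a$, $q$ and $G$. So one level sends volume at most $84|S|$.

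Now suppose that $W_j$ contains no wide cell. Let $F$ be the cell of $P_{\ell_j-1}$ containing $G$, and let $u-\pi$ be its left end. The window $W_j$ is not inside $F$, so by (2) it contains $[u-\pi,u)$. In particular, $G$ is the first wide cell of $P_a$ in $F$.

**Case 4: $\pi\ge2Dq$.** Choose $s$ with $2^{s+1}\le\pi<2^{s+2}$, and use the left piece $S$ of $F$ of length $2^s$. It lies in $W_j$, and $|S|\ge q$. Given $S$, the values $a$ and $q$ determine $G$. There are at most $D$ indices, and $q$ is a power of two below $2|S|/D$. So one level sends volume at most
$$D\cdot84\cdot\frac{4|S|}{D}=336|S|.$$

**Case 5: $\pi<2Dq$.** We keep the placement $I$. We assign it to the zone with anchor $u$ formed by $G$ and the at most two preceding cells of $P_a$. Counting both orientations, these zones have overlap at most $6D$.

We claim that all requests in one zone have the same level. Suppose the zone contains requests of $j$ and $j'$ with $\ell_{j'}<\ell_j$, and let $F$, $\pi$ and $q$ be as defined for $j$. By nestedness, $G\subseteq K_{j'}\subseteq F$. By (2), the point $u$ is interior to $W_{j'}\subseteq H_{j'}$. It is therefore at distance at least $48|H_{j'}|$ from the left end of $K_{j'}$. Thus
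$$|H_{j'}|\le\pi<2Dq\le D|G|.$$
So $u$ is critical for $H_{j'}$, and $j'$ is exceptional, a contradiction.

Consequently each zone has load at most 28, and the requests of Case 5 have load $O(D)$ in total. The jobs with weight at least $1/2$ in Case 5 are easy by Lemma 4. The others have weight at least $1/2$ in Cases 1–4, and are easy by Lemma 9. ∎

### 4.2 Exceptional jobs

Suppose first that $D\ge\log n$. Split $[0,T)$ recursively at median points of $E$, down to the segments. Each interval that is split forms a zone, anchored at its splitting point. These zones have overlap $O(\log n)=O(k)$. Every window touches the anchor of the smallest zone containing it, so all jobs are easy by Lemma 4.

From now on assume $D<\log n$, and set
$$\beta=\lceil\log^{1/5}n\rceil\ge2,\qquad b=16\beta.$$

**Lemma 12.** *The exceptional jobs can be partitioned into $O(1)$ easy sets and 12 groups. Each job $j$ of a group gets a dyadic interval $R_j\supseteq W_j$, its region, such that within each group:*

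1. *regions of the same level are equal or disjoint, and at most $b$ jobs of one level share a region;*
2. *$R_j$ lies in $K_j$, at distance at least $48|R_j|$ from both ends;*
3. *$|W_j|<2bp_j$.*

*Proof.* For each level, split each home recursively. An interval with $\nu\ge1$ critical points of the home in its interior is cut at every $\lceil\nu/\beta\rceil$-th such point. This uses at most $\beta$ cut points, and leaves fewer than $\nu/\beta$ critical points inside each part. Since $4D^2<\beta^{12}$, the process ends within 12 rounds.

For an exceptional job $j$, let $A_j\supseteq W_j$ be the first interval in this process that is cut in the interior of $W_j$. Consider a placement of $j$ with no cut point of $A_j$ in its interior. It lies in one part of $A_j$, and $W_j$ touches an end of that part. Taking every part once with each end as anchor gives zones of overlap at most $24D$. By Lemma 4, the jobs with $x'$-weight at least $1/2$ on such placements are easy.

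Every other job has $x'$-weight at least $1/2$ on placements containing a cut point of $A_j$. Each level has load at most 8 in $x'$. Hence at most $16\beta=b$ of these jobs share both a level and an interval $A_j$. Group these jobs by the round in which $A_j$ is cut. Within a group, the distinct intervals $A_j$ of one level are disjoint.

Among the jobs sharing a level and an interval, those with $|W_j|\ge2bp_j$ fit on one machine. To see this, place them in order of nondecreasing width. Each earlier job forbids starting points of total length at most $2p_j$, while $|W_j|-p_j>2(b-1)p_j$. These jobs need at most $D$ machines per group, so they are easy.

Finally, apply Lemma 8 to each group with the intervals $A_j$. For each job that is left, let $R_j$ be the Whitney interval of $A_j$ containing $W_j$. Property 2 holds because $A_j\subseteq K_j$. ∎

### 4.3 Concluding the proof

Fix a group from Lemma 12. If $R_{j'}\subseteq R_j$, then $W_{j'}\subseteq K_j$, so $\ell_{j'}\le\ell_j$. Thus all jobs with the same region have the same level. By property 1, a region strictly inside another has a strictly lower level. The regions are dyadic, so they form a forest under inclusion, with at most $D$ nodes on each root-to-leaf path.

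Suppose $W_j$ meets a region $R'\subsetneq R_j$. Since $R'$ has lower level, $W_j$ is not inside the cell of that level containing $R'$. Property 2 gives $|W_j|\ge48|R'|$, and property 3 then gives
$$p_j>|R'|/b.\tag{3}$$

Let the *scale* of a region $R$ be $\lfloor\log_b|R|\rfloor$. Contract every edge of the forest that joins two regions of equal scale. For a node $v$ of the contracted forest, let $H_v$ be its largest region. All regions of $v$ are dyadic subintervals of $H_v$ longer than $|H_v|/b$. There are fewer than $2b$ of them, so $v$ has at most $N=2b^2=O(\log^{2/5}n)$ jobs.

Let $j$ be a job of $v$, and suppose $W_j$ meets $H_u$ for a node $u$ three generations below $v$. Let $w$ be the child of $v$ on the path to $u$. The interval $H_w$ meets $W_j$ and has smaller scale than $R_j$, so $H_w\subsetneq R_j$. The scales of $u$ and $w$ differ by at least two. By (3),
$$p_j>|H_w|/b>|H_u|.$$

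Now split the nodes by depth modulo 3. In each class, make the ancestor three generations up the new parent. This gives three $N$-separated instances per group. Together with Lemma 11 and the easy sets removed earlier, this proves Lemma 10. ∎

## 5 The final algorithm

It remains to schedule the separated instances. A dynamic program places most of their jobs with load at most $k$, and Lemma 4 places the rest.

**Lemma 13.** *An $N$-separated instance can be scheduled with load $O(k)$, in time $(2N+2)!$ times a polynomial in the input size.*

*Proof.* For an interval $B$, let $B^\circ$ be its largest subinterval with endpoints in $E$, possibly empty. We define a value $\Phi(v,I)$ for each node $v$ and each interval $I$ with endpoints in $E$, working from the leaves upward.

Let $\sigma$ be a schedule, with integral endpoints, of all jobs of $v$. The endpoints of its placements cut $I$ into *blocks*. Let $\sigma(B)$ be the number of placements containing the block $B$. Set
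$$\Phi(v,I)=\min_\sigma\ \max_{B}\Big(\sigma(B)+\max_{u\text{ child of }v}\Phi(u,B^\circ)\Big),\tag{4}$$
where $\Phi(u,\emptyset)=0$ and an empty maximum is zero.

By induction, $\Phi(v,I)$ is monotone in $I$. Now fix an optimal schedule, and take each $\sigma$ from it. Another induction shows that $\Phi(v,I)$ is at most the maximum load, over points of $I$, of the jobs in the subtree of $v$. In particular, $\Phi(v,I)\le k$.

*Computing $\Phi$.* To test whether $\Phi(v,I)\le\mu$, try every order of the endpoints of the placements and the two ends of $I$. Treat these at most $2N+2$ points as integer variables. The order, the widths, the windows and the ends of $I$ give difference constraints and bounds.

For consecutive variables $z\le z'$ between the ends of $I$, the order determines the number $c$ of placements covering $[z,z')$. If $c>\mu$, add the constraint $z'\le z$. Otherwise consider each child $u$ and each pair $e<e'$ in $E$ with $c+\Phi(u,[e,e'))>\mu$, and add the implication
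$$z'\ge e'\ \Longrightarrow\ z\ge e+1.$$
By monotonicity, these conditions say exactly that every block contributes at most $\mu$ in (4).

Use Bellman–Ford to find the least solution of the difference constraints and bounds, or to detect infeasibility. If this solution violates an implication, then its premise holds in every solution. Add its conclusion as a bound and repeat. Each implication is added at most once, so each order takes polynomial time.

*Placing most jobs.* Start with a call $(v,[0,T))$ for every root $v$. A call $(v,I)$ takes a schedule $\sigma$ attaining (4), and uses it for those jobs of $v$ whose windows lie in $I$. It then calls $(u,B^\circ)$ for every child $u$ and block $B$ such that $B^\circ$ contains a window from the subtree of $u$. The calls at one node have disjoint intervals. So there are at most $n$ of them, and no job is placed twice.

Fix a point $t$. The calls $(v,I)$ with $t\in I\cap H_v$ form a chain of length at most $D$. Let $\sigma_1,\sigma_2,\dots$ be their schedules, and let $\sigma_i(t)$ count the placements of $\sigma_i$ containing $t$. Applying (4) along the chain gives
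$$\sum_i\sigma_i(t)\le k.\tag{5}$$
So the jobs placed in this way have load at most $k$.

*Placing the other jobs.* Let $j$ be an unplaced job. On the path from the root to its node, take the last call $(v,I)$ with $W_j\subseteq I$. Let $\sigma$ be the schedule of that call, and let $u$ be the next node on the path. The window $W_j$ lies in $I\cap H_u$ but not inside a block. So its interior contains an endpoint of a placement of $\sigma$. We treat right endpoints; left endpoints are symmetric.

List the right endpoints of $\sigma$ in the interior of $H_u$, with repetitions, as $z_1\ge z_2\ge\cdots$, and put $z_0=\infty$. Define
$$Z_i=I\cap H_u\cap(-\infty,z_{i-1}),$$
a zone with anchor $z_i$. If $i$ is the least index such that $z_i$ is interior to $W_j$, then $W_j\subseteq Z_i$. Assign $j$ to this zone.

By separation, the placement ending at $z_i$ is longer than $H_u$. So it contains all of $H_u$ to the left of $z_i$. A point of $Z_i$ therefore lies in at least $i-1$ placements of $\sigma$.

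Counting both kinds of endpoints, a call creates at most $2(\sigma(t)+1)$ zones containing $t$, and only calls in the chain of $t$ create any. By (5), the zones have overlap at most $2k+2D$. Lemma 4, applied to $x$, schedules the unplaced jobs with load $O(k)$. ∎

For $N=O(\log^{2/5}n)$ we have $(2N+2)!=n^{o(1)}$. All other steps are deterministic and polynomial. Indeed, there are $O(n)$ levels, each interval has $O(\log T)$ pieces, and we construct only the Whitney intervals that some job uses. The algorithm never needs the value of $k$. Lemmas 10 and 13 now give our main result.

**Theorem 14.** *There is a deterministic polynomial-time $O(1)$-approximation algorithm for machine minimization, that is, for strip packing with windows when all heights are equal.*

## 6 Extension to arbitrary heights

Let $OPT$ be the optimal packing height, and let $h_{\max}\le OPT$ and $h_{\min}$ be the largest and smallest heights of a rectangle.

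For $0\le i<\lceil\log\log n\rceil$, let class $i$ contain the rectangles with heights in $(h_{\max}/2^{i+1},\,h_{\max}/2^i]$. In an optimal packing, a vertical line crosses at most $2^{i+1}OPT/h_{\max}$ of them. Theorem 14 therefore packs the class into $O(2^iOPT/h_{\max})$ rows of height $h_{\max}/2^i$. Each nonempty class uses height $O(OPT)$.

The remaining rectangles have height at most $h_{\max}/\log n$. Weight each placement by the height of its rectangle. The proof of Lemma 5 then gives a fractional schedule on candidates of load at most $6\,OPT+h_{\max}\le7\,OPT$, and we find such a schedule by linear programming.

Choose one placement per rectangle independently from this fractional schedule. The load at a point is a sum of independent variables in $[0,OPT/\log n]$, with mean at most $7\,OPT$. Only polynomially many points need to be checked. By Chernoff's bound, the load is $O(OPT)$ with high probability, and pessimistic estimators [21] make the choice deterministic.

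Gergov [11] showed that rectangles with fixed horizontal positions and load $L$ can be packed in polynomial time into height at most $3L$. So these rectangles also use height $O(OPT)$. Stacking all the packings proves the following.

**Theorem 15.** *Strip packing with windows has a deterministic polynomial-time approximation algorithm with ratio*
$$O\big(\min\{\log\log n,\ 1+\log(h_{\max}/h_{\min})\}\big).$$

The proof uses the optimal solution only through its load. The same ratio therefore holds for minimizing the peak demand of non-preemptive tasks with time windows.

## 7 Conclusions

We have shown that the best polynomial-time approximation ratio for machine minimization is a constant. Our constant is far from the lower bound of 2, and determining the right value remains open, in both polynomial and pseudo-polynomial time.

For arbitrary heights we do not obtain a constant ratio. The factor $\log\log n$ arises only from packing the height classes separately. Removing it seems to require a version of Lemma 2 in which rectangles of different heights share the rounding loss.
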